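\documentclass[10pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\bw}{\mathbf w}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Radiative instability of vortex columns in the stratified and rotating Boussinesq equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
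\maketitle

\begin{abstract}
A vortex with radially decreasing vorticity is stable in the plane, and the Lamb--Oseen vortex is spectrally stable in a homogeneous three-dimensional fluid. We prove that a strong stable stratification makes such vortices unstable, through the emission of internal waves. Without background rotation, every smooth column with positive angular velocity, positive circulation and rapidly decaying vorticity has growing long waves once the buoyancy frequency $N$ exceeds its maximal angular velocity. At vertical wavenumber $k$ the growth rate is an explicit multiple of $(k/N)^6$ plus a critical layer term, and the two are comparable when the vorticity decays like $r^{-6}$. With background rotation, every such column with compactly supported vorticity is unstable once $N$ is large compared with the vorticity and the Coriolis parameter, however small the Rossby number. Both instabilities are nonlinear, and they persist at small viscosity for perturbations of the size of any power of the viscosity.
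\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statements of results}

On $\R^2\times(\R/H\Z)$, with buoyancy frequency $N>0$, Coriolis parameter $f\in\R$ and viscosity $\nu\geq0$, the Boussinesq equations for the velocity $u$ and the buoyancy $b$ are
\begin{equation}\label{eq:B}
\partial_tu+u\cdot\nabla u+fe_z\times u+\nabla p=Nb\,e_z+\nu\Delta u,\qquad
\partial_tb+u\cdot\nabla b+Nu_z=\nu\Delta b,\qquad \nabla\cdot u=0.
\end{equation}
In cylindrical coordinates $(r,\theta,z)$, each vortex column $\bar u=r\Omega(r)e_\theta$, $b=0$, is steady when $\nu=0$. For $\nu>0$ it evolves as $\e^{\nu t\Delta}\bar u$. We call $\Omega$ the angular velocity and $W=2\Omega+r\Omega'$ the vorticity, and we set
\[
\Lambda=2\Omega+f,\qquad Z=W+f.
\]
For $\nu=0$, linear perturbations proportional to $\e^{i(m\theta+kz-\omega t)}$ satisfy, with $\sigma=\omega-m\Omega(r)$,
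\begin{equation}\label{eq:lin}
\begin{gathered}
-i\sigma u_r-\Lambda u_\theta=-p',\qquad -i\sigma u_\theta+Zu_r=-\frac{im}{r}p,\qquad -i\sigma u_z=-ikp+Nb,\\
-i\sigma b+Nu_z=0,\qquad (ru_r)'+imu_\theta+ikru_z=0.
\end{gathered}
\end{equation}
We call $\omega$ an \emph{unstable frequency} for $(m,k)$ if $\Im\omega>0$ and the linearized equations have a nonzero solution of this form with $(u,b)\in L^2(r\dd r)$. The corresponding mode grows like $\e^{t\Im\omega}$.

\subsection{Background}

In a homogeneous fluid the standard monotone vortices are stable. Bedrossian, Coti Zelati and Vicol \cite{BCV} proved that linear planar perturbations of a strictly decreasing vortex undergo inviscid damping, apart from the radial modes and the translations; see also Ionescu and Jia \cite{IJ}. Gallay and Smets \cite{GS} proved spectral stability in three dimensions for a class that includes the Lamb--Oseen vortex. Miao, Ren and Zhang \cite{MRZ} study the linear asymptotic stability of columns driven by the Coriolis force. The unstable columns of Albritton and O\.za\'nski \cite{AO} carry an axial flow.

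Physicists have long predicted a different outcome when the surrounding medium supports waves. An oscillation of the vortex can have negative energy, and then it grows as it radiates. Broadbent and Moore \cite{BM} found this effect for a Rankine vortex emitting sound, and Ford \cite{Ford} found it for a patch of potential vorticity in rotating shallow water. For \eqref{eq:B} it was studied by Billant and Le Diz\`es \cite{BL,LB}, by Riedinger, Le Diz\`es and Meunier \cite{RLM}, and, with rotation, by Park and Billant \cite{PB}. At small Rossby number it is one of the mechanisms by which balanced flows emit waves \cite{Van}. These works rest on numerical computation or formal asymptotics. To our knowledge the instability has not been proved for any smooth vortex. The unstable manifold theory for stratified flows in \cite{LWZ} addresses the complementary passage from spectral to nonlinear instability.

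The answer is delicate for smooth profiles. The growth rates are tiny, and the wave is damped at its critical layer, where $\sigma=0$ \cite{BDL}. Schecter and Montgomery \cite{SM} showed formally that this damping can suppress the growth of a given mode. This leaves the question of whether a suitably shaped vortex can be stable. We show that for strong stratification none can, within the classes described below.

Our starting point is the idea that organizes \cite{BCV}. Because of translation invariance, the planar Rayleigh equation with $m=1$ has an explicit solution for \emph{every} value of the spectral parameter (see also \cite{SR}). In \cite{BCV} the Green's function is built from this solution by reduction of order, and the other modes are obtained by factoring it out and solving a Volterra equation. We factor it out of the three-dimensional stratified problem, and follow the translation mode as it leaves the origin of the spectrum. The imaginary part of its frequency is smaller than the real part by a factor $(k/N)^4$, and we extract it from an exact flux identity. The same flux, combined with Rouch\'e's theorem, handles the rotating case without any expansion of the eigenvalue.

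\subsection{Statement of main results}

We impose two conditions on the column:
\begin{enumerate}[label=(V\arabic*)]
\item\label{V1} $W(|x|)$ is smooth on $\R^2$ and $|\nabla^jW|\lesssim_j\brak r^{-6-j}$ for all $j\geq0$;
\item\label{V2} $\Omega>0$ on $[0,\infty)$ and $\Gamma:=\int_0^\infty W r\dd r>0$.
\end{enumerate}
Condition \ref{V2} holds whenever $W\geq0$ and $W(0)>0$. No monotonicity is required.

\begin{theorem}[Long waves]\label{thm:long}
Assume \ref{V1}--\ref{V2}, let $f=0$ and fix $N_0>\max\Omega$. For $N\geq N_0$ and $\eps=k/N>0$ define
\[
a=\frac1{2\Gamma}\int_0^\infty\frac{r^3\Omega^4}{1-\Omega^2/N^2}\dd r,\qquad \omega_0=a\eps^2,\qquad r_*=\sqrt{\Gamma/\omega_0},\qquad
\gamma=\frac\pi4\Big(\Gamma a^2\eps^6+r_*W'(r_*)\Big).
\]
There are $\eps_0,C>0$, depending only on $W$ and $N_0$, such that the following holds for $\eps\leq\eps_0$. If $\gamma>C\eps^{13/2}$, then the disc $|\omega-\omega_0|\leq\omega_0/2$ contains exactly one unstable frequency for $(1,k)$, and
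\[
|\omega-\omega_0|\leq C\eps^3,\qquad |\Im\omega-\gamma|\leq C\eps^{13/2}.
\]
If $\gamma<-C\eps^{13/2}$, then this disc contains none.
\end{theorem}

\begin{theorem}[Arbitrary rotation]\label{thm:rot}
Assume \ref{V1}--\ref{V2}, and that $W$ has compact support. There are $C_*,\eps_*>0$, depending only on $W$, such that $(m,k)$ has an unstable frequency whenever
\[
C_*(1+|f|)\leq m\leq N/C_*,\qquad \eps_*\leq k/N\leq2\eps_*.
\]
\end{theorem}

\begin{theorem}[Nonlinear instability]\label{thm:nl}
Assume \ref{V1}, and suppose that some $(m,k)$ with $0\neq k\in\frac{2\pi}H\Z$ has an unstable frequency. For every $M\geq1$ there are $c_0,\delta_0>0$ and $\bw^{in}\in H^\infty$ with the following property. If $0<\delta\leq\delta_0$ and $0\leq\nu\leq\delta^{1/M}$, then the solution of \eqref{eq:B} with data $(\bar u,0)+\delta\bw^{in}$ is classical up to a time $T\approx\log(1/\delta)$, at which
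\[
\Big\|u(T)-\frac1H\int_0^Hu(T)\dd z\Big\|_{L^2}\geq c_0.
\]
\end{theorem}

The solution thus moves a fixed distance away from all columnar flows, and in particular from all translates of the vortex. Choosing admissible wavenumbers in Theorems \ref{thm:long} and \ref{thm:rot} gives the following.

\begin{corollary}\label{cor}
Assume \ref{V1}--\ref{V2}. The column is spectrally unstable, and nonlinearly unstable in the sense of Theorem \ref{thm:nl}, in each of these cases:
\begin{enumerate}[label=(\alph*)]
\item $f=0$, $W'=o(r^{-7})$, $N\geq N_0>\max\Omega$, and $NH$ is large in terms of $W$ and $N_0$;
\item $W$ has compact support and $N\geq C(1+|f|+H^{-1})$, where $C$ depends only on $W$.
\end{enumerate}
\end{corollary}

\begin{remark}
The Lamb--Oseen vortex $W=2\e^{-r^2}$ falls under (a) for every $N>1$. Theorem \ref{thm:long} is uniform as $N\to\infty$, so the growth rate at a fixed small $k/N$ does not vanish for strong stratification.
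\end{remark}

\begin{remark}
The two terms of $\gamma$ come from radiation and from the critical layer. If $r^7W'(r)\to-w_\infty$, the long wave grows when $w_\infty<\Gamma^4/a$ and does not grow when $w_\infty>\Gamma^4/a$. So $r^{-6}$ is the exact borderline decay for this mode.
\end{remark}

\begin{remark}
Replacing $\bar u$ by $\rho\bar u$ and rescaling time replaces $(f,N)$ by $(f,N)/\rho$. Hence, if $N\geq2C|f|$, case (b) applies to $\rho\bar u$ for all small $\rho>0$. Cyclones and anticyclones are therefore unstable at arbitrarily small Rossby number, with $N/f$ fixed.
\end{remark}

\begin{remark}
The frequency $\omega_0$ was computed formally by Billant \cite{Bil}, and the growth of this mode was seen numerically for the Lamb--Oseen vortex in \cite{LB,RLM}. The wave geometry behind Theorem \ref{thm:rot} is that of \cite{Ford,BL,PB} and of the ergoregion instability \cite{Fri}. We make no claim for $N\leq\max\Omega$, where the integral defining $a$ is singular, or for noncompact vorticity when $f\neq0$. We give no lower bound for the growth rate in Theorem \ref{thm:rot}.
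\end{remark}

Throughout, $\brak r=(1+|r|^2)^{1/2}$. The symbols $\lesssim$, $\approx$ and $O(\cdot)$ hide constants whose dependence is specified in each section.

\section{Preliminaries and outline of the proof}

\subsection{Skew-symmetric structure and the unstable spectrum}

Let $\cL$ be the inviscid linearized operator acting on $\bw=(u,b)$, and let $\mathbb P$ be the Leray projection, acting on the velocity only. For an integer $s\geq0$ and a wavenumber $k$ compatible with the period, $X^s_{m,k}$ denotes the space of $\bw\in H^s$ with $\nabla\cdot u=0$ whose cylindrical components are proportional to $\e^{i(m\theta+kz)}$.

\begin{lemma}\label{lem:spec}
The operator $\cL$ is bounded on $X^s_{m,k}$. Its spectrum in $\{\Re\lambda>0\}$ consists of isolated eigenvalues, with eigenfunctions in $H^\infty$. Let $\lambda_{m,k}$ be the largest real part of these eigenvalues, or $0$ if there are none. Then $\lambda_{m,k}\leq\sup|r\Omega'|$ and $\lambda_{0,0}=0$. For every $\mu>\lambda_{m,k}$ we have $\|\e^{t\cL}\|_{X^s_{m,k}\to X^s_{m,k}}\lesssim_{s,m,k,\mu}\e^{\mu t}$, $t\geq0$.
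\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:spec}]
On this space $\cL=\mathcal S+\mathcal K$, where
\[
\mathcal S\bw=-\mathbb P\big(im\Omega u+\Lambda e_z\times u-Nbe_z,\ im\Omega b+Nu_z\big),\qquad
\mathcal K\bw=-\mathbb P\big(r\Omega'u_re_\theta,\,0\big).
\]
The operator $\mathcal S$ is the projection of a skew-Hermitian matrix multiplier with bounded derivatives. So $\e^{t\mathcal S}$ is unitary on $X^0_{m,k}$, and $\frac{\rm d}{{\rm d}t}\|\e^{t\mathcal S}\bw\|_{H^s}\lesssim\|\e^{t\mathcal S}\bw\|_{H^{s-1}}$ for $s\geq1$. The group therefore grows polynomially on each $X^s_{m,k}$, and $\lambda-\mathcal S$ is invertible there when $\Re\lambda>0$.

Put $x_h=re_r$ and $w=x_h\cdot u$. Incompressibility gives
\[
\nabla w=im\,e_z\times u-iku_zx_h+ikw\,e_z.
\]
Moreover $r\Omega'u_re_\theta=(\Omega'/r)\,w\,e_z\times x_h$, and $\Omega'/r$ is smooth and $O(\brak r^{-4})$ with all its derivatives. Hence this field is bounded in $\brak r^{-2}H^{s+1}$ by $\|\bw\|_{H^s}$. Thus $\mathcal K$ is compact on $X^s_{m,k}$ and gains one derivative.

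The analytic Fredholm theorem now describes the spectrum in $\{\Re\lambda>0\}$. Eigenfunctions satisfy $\bw=(\lambda-\mathcal S)^{-1}\mathcal K\bw$, so they lie in $H^\infty$, and this part of the spectrum does not depend on $s$. The growth bound of a bounded generator equals its spectral bound. Finally $\|\mathcal K\|_{X^0_{m,k}\to X^0_{m,k}}\leq\sup|r\Omega'|$, and $w=0$ if $m=k=0$.
\end{proof}

\subsection{The Rayleigh system and the translation mode}

Let $m\geq1$, $k>0$ and $\Im\omega>0$. Set
\[
A=iru_r,\qquad B=ru_\theta,\qquad X=(A,B),\qquad \kappa=\frac{k^2}{N^2-\sigma^2}.
\]
The second, third and fourth equations of \eqref{eq:lin} give
\begin{equation}\label{eq:rec}
mp=\sigma B+ZA,\qquad u_z=-\kappa\sigma p/k,\qquad b=iN\kappa p/k.
\end{equation}
The first reads $rp'=\sigma A+\Lambda B$. Differentiating the formula for $p$ and using $Z=\Lambda+r\Omega'$, we find that the first and fifth equations are equivalent to the \emph{Rayleigh system}
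\begin{equation}\label{eq:R}
A'=\frac mrB-r\kappa\sigma p,\qquad B'=\Big(\frac mr-\frac{W'}\sigma\Big)A+r\kappa Zp.
\end{equation}
In terms of $\Xi=mA/\sigma$ and $p$, the same system is
\begin{equation}\label{eq:R2}
r\Xi'=-\frac{m\Lambda}\sigma\Xi+m\Big(\frac{m^2}{\sigma^2}-r^2\kappa\Big)p,\qquad
rp'=\frac{\sigma^2-\Lambda Z}m\Xi+\frac{m\Lambda}\sigma p.
\end{equation}
Both systems are traceless, and we use them also for real $\omega$ wherever their coefficients are finite. The wavenumber of the emitted wave is
\begin{equation}\label{eq:beta}
\beta=k\sqrt{\frac{\omega^2-f^2}{N^2-\omega^2}}.
\end{equation}
For $N>|f|$ we take the branch that is positive on $(|f|,N)$. It has $\Im\beta>0$ when $\Re\omega>0$ and $\Im\omega>0$.

\begin{lemma}\label{lem:match}
Let $\Im\omega>0$. Suppose that $X^0$ and $X^\infty$ are nonzero solutions of \eqref{eq:R}, that $X^0=O(r)$ at the axis, and that $X^\infty$ decays exponentially at infinity. Then $\omega$ is an unstable frequency if and only if they are proportional.
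\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:match}]
If they are proportional, \eqref{eq:rec} gives a square integrable solution of \eqref{eq:lin} with $u,b,p$ bounded. Cutting off at distance $\rho$ from the axis produces an error $O(\rho)$ in the weak formulation, so the equations hold across the axis.

Conversely, an unstable mode is smooth by Lemma \ref{lem:spec}. Hence $X=O(r)$ at the axis, and $X\in L^2(\dd r/r)$. Its Wronskians with $X^0$ and $X^\infty$ are constant. The first tends to zero at the axis and the second is integrable at infinity, so both vanish.
\end{proof}

For $m=1$ and $f=k=0$, system \eqref{eq:R2} has the solution $\Xi=r$, $p=p_0:=r(\omega^2-\Omega^2)$ for every $\omega$. This is the explicit solution of \cite{BCV}, a rigid oscillation of the whole plane. Factoring it out gives the next lemma.

\begin{lemma}\label{lem:trans}
Let $m=1$ and $f=0$. In the unknowns $(\xi,Y)$ defined by $\Xi=r\xi$ and $p=p_0\xi+Y/r$, system \eqref{eq:R2} is
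\begin{equation}\label{eq:xiY}
\xi'=\frac Y{r^3\sigma^2}-\kappa p,\qquad Y'=r\kappa p_0p.
\end{equation}
Moreover $A=r\sigma\xi$ and $B=r(\omega+\Omega-W)\xi+Y/(r\sigma)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:trans}]
Substitute, using $p_0/(r\sigma^2)=1+2\Omega/\sigma$ and $p_0'=\sigma^2-2\Omega W+2\Omega p_0/(r\sigma)$.
\end{proof}

\subsection{Outline of the proof for $m=1$}

We compare $X^0$ and $X^\infty$ at the radius $R=r_*/2$. For $r\leq R$ there is no critical layer, and \eqref{eq:xiY} can be solved by iteration. For $r\geq R$ the system is a small perturbation of Bessel's equation, once the pole $W'/\sigma$ has been removed by a change of unknown. This gives a dispersion function close to $\omega/\omega_0-1$. On the real axis its imaginary part is computed from the flux $\Im(\bar AB)$, which is constant except for a jump at the critical layer. A harmonic measure estimate transfers this information to the zero.

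\subsection{Outline of the proof for large $m$}

We place the critical layer outside the support of $W$. Around it solutions are exponentially growing or decaying, and this barrier separates a trapped wave inside from a radiating wave outside. The flux of $X^\infty$ is always negative. We find a rectangle of frequencies such that the flux of $X^0$ beyond the barrier is nonnegative on the boundary and negative at an interior point. Rouch\'e's theorem then forces the two solutions to match.

\section{The long wave mode $m=1$}

In this section $m=1$, $f=0$, $\eps$ is small, and constants depend only on $W$ and $N_0$. By \ref{V1}--\ref{V2},
\[
\Omega\approx\brak r^{-2},\qquad r^2\Omega=\Gamma+O(r^{-4}),\qquad r^3\Omega'=-2\Gamma+O(r^{-4}),\qquad a\approx1.
\]
We write
\[
\omega=\omega_0(1+\tau),\quad|\t\tau|\leq\tfrac12,\qquad R=\tfrac12r_*\approx\eps^{-1},\qquad \cM[X]=4\,\frac{B+A}{B-A}\Big|_{r=R}.
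\]
Then $\Gamma/R^2=4\omega_0$, and $\kappa=\eps^2/(1-\sigma^2/N^2)$ satisfies $|\kappa|\approx\eps^2$.

\subsection{The solution regular at the axis}

\begin{lemma}\label{lem:in}
There is a solution $X^0=O(r)$ of \eqref{eq:R} on $(0,R]$, holomorphic in $\tau$ and real for real $\tau$, such that $\cM[X^0]=\tau+O(\eps)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:in}]
On $[0,R]$ we have $\Omega\geq3\omega_0$. Hence $|\sigma|\approx\brak r^{-2}$ and $|p_0|\lesssim r\brak r^{-4}$. Given $p$ with finite norm $\|p\|=\sup_{r\leq R}\brak r^3|p|/r$, define
\[
Y(r)=\int_0^rt\kappa p_0p\dd t,\qquad \xi(r)=1+\int_0^r\Big(\frac Y{t^3\sigma^2}-\kappa p\Big)\dd t.
\]
Then $|Y|\lesssim\eps^2r^4\brak r^{-4}\|p\|$ and $|\xi-1|\lesssim\eps^2r^2\|p\|$, so
\[
\|p_0(\xi-1)+Y/r\|\lesssim\eps^2R\|p\|\lesssim\eps\|p\|.
\]
The affine map $p\mapsto p_0\xi+Y/r$ is therefore a contraction. Its fixed point solves \eqref{eq:xiY} and satisfies $\|p-p_0\|\lesssim\eps$. It is holomorphic in $\tau$ and real for real $\tau$.

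Since $\kappa p_0^2=\eps^2r^2\Omega^4/(1-\Omega^2/N^2)+O(\eps^4r^2\Omega^3)$, the definition of $\omega_0$ gives
\[
Y(r)=2\Gamma\omega_0+O(\eps^3+\eps^2\brak r^{-4}).
\]
On $[1,R]$ we have $r^{-3}\sigma^{-2}=r(\Gamma-\omega r^2)^{-2}(1+O(r^{-4}))$, and $|\omega|r^2\leq3\Gamma/8$. Consequently
\[
\xi(R)=1+2\Gamma\omega_0\int_0^R\frac{t\dd t}{(\Gamma-\omega t^2)^2}+O(\eps)=\frac{4-\tau}{3-\tau}+O(\eps).
\]
Insert this into Lemma \ref{lem:trans}, together with $\Omega(R)=4\omega_0+O(\eps^6)$ and $W(R)=O(\eps^6)$. The result is
\[
X^0(R)=R\omega_0\big[(\tau-4,\ \tau+4)+O(\eps)\big].\qedhere
\]
\end{proof}

\subsection{The outgoing solution and the critical layer}

\begin{lemma}\label{lem:out}
For $\Im\tau>0$ there is an exponentially decaying solution $X^\infty$ of \eqref{eq:R} on $[R,\infty)$. The function $\cM[X^\infty]$ is holomorphic in $\tau$, extends continuously to $\Im\tau=0$, and is $O(\eps)$. For real $\tau$,
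\begin{equation}\label{eq:ImM}
\Im\cM[X^\infty]=\gamma/\omega_0+O\big(\eps^4(|\tau|+\eps)\big).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:out}]
\emph{Step 1: removal of the pole.} Let $\rho=r/R\geq1$ and $x=\Omega(r)/\omega_0\approx\rho^{-2}$. Regard $\Upsilon=W'/\Omega'$ as a function of $x$. By \ref{V1}, $|\Upsilon|+x|\partial_x\Upsilon|\lesssim\eps^4x^2$. Define
\[
\ell(r)=-\int_r^\infty\frac{W'}\sigma\dd t=\int_0^x\frac{\Upsilon(x')}{1+\tau-x'}\dd x'.
\]
Put $x_0=1+\Re\tau$. For $x\leq1/4$ we estimate the integral directly, and otherwise we subtract $\Upsilon(x_0)$ from the numerator and integrate the constant term. This gives
\[
|\ell|\lesssim\eps^4\rho^{-6}L,\qquad L:=1+\big|\log|x-x_0|\big|.
\]
It also shows that $\tau\mapsto\ell$ extends continuously to $\Im\tau=0$, with values in $L^q_{loc}$ for all $q<\infty$. For real $\tau$ let $r_c$ be the critical radius, $\Omega(r_c)=\omega$. Then $R<r_c<3R$ and
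\begin{equation}\label{eq:Iml}
\Im\ell=\pi\frac{W'(r_c)}{|\Omega'(r_c)|}\mathbf 1_{r<r_c}.
\end{equation}

Set $\tilde X=(A,\tilde B)=(A,B+\ell A)$, $\mu_1=-r\kappa\sigma W$ and $\mu_2=r^{-1}-r\kappa\sigma^2$. Then \eqref{eq:R} becomes $\tilde X'=(M_0+E)\tilde X$, where
\[
M_0=\begin{pmatrix}0&r^{-1}-\beta^2r\\ r^{-1}&0\end{pmatrix},\qquad
E=\begin{pmatrix}\mu_1-\ell\mu_2&r(\beta^2-\kappa\sigma^2)\\ r\kappa W^2+2\ell\mu_1-\ell^2\mu_2&\ell\mu_2-\mu_1\end{pmatrix}.
\]
Let $\zeta=\beta r$, so that $|\zeta|\approx\eps^2\rho$ and $0\leq\arg\zeta\leq\pi/4$. On $[R,\infty)$ we have $|\sigma|\lesssim\eps^2$, $r|\mu_1|\lesssim\eps^8\rho^{-4}$, $r|\mu_2|\lesssim\rho^2$ and $|\beta^2-\kappa\sigma^2|\lesssim\eps^4\Omega$. Hence
\[
r|E_{11}|\lesssim\eps^4\rho^{-4}L,\qquad r|E_{12}|\lesssim\eps^4,\qquad r\brak\zeta|E_{21}|\lesssim\eps^8\rho^{-9}L^2.
\]
With $S=\operatorname{diag}(\brak\zeta^{1/2},\brak\zeta^{-1/2})$ it follows that
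\begin{equation}\label{eq:E}
\int_R^\infty|S^{-1}ES|\dd r\lesssim\eps^4+\eps^4\int_1^\infty\frac{{\rm d}\rho}{\rho\brak{\eps^2\rho}}\lesssim\eps.
\end{equation}

\emph{Step 2: the Volterra equation.} Let $h=\frac{i\pi}2H_1^{(1)}$ and $g=2J_1$, where $H_1^{(1)}$ and $J_1$ are the Hankel and Bessel functions. The matrix $\Phi$ with columns $\Phi_1=(\zeta h'(\zeta),h(\zeta))$ and $\Phi_2=(\zeta g'(\zeta),g(\zeta))$ solves $\Phi'=M_0\Phi$, and $\det\Phi=-2$. The standard expansions at $0$ and $\infty$ \cite{Olv} give
\[
|S^{-1}\Phi_1|\lesssim d,\qquad|S^{-1}\Phi_2|\lesssim1/d,\qquad d(r):=|\zeta|^{-1}\brak\zeta\e^{-\Im\zeta}.
\]
Since $d$ is decreasing and $\det S=1$,
\[
|S(r)^{-1}\Phi(r)\Phi(t)^{-1}S(t)|\lesssim d(r)/d(t)\qquad\text{for }t\geq r.
\]
By \eqref{eq:E}, the integral operator in
\[
\tilde X(r)=\Phi_1(r)-\int_r^\infty\Phi(r)\Phi(t)^{-1}E(t)\tilde X(t)\dd t
\]
has norm $O(\eps)$ for $\sup|S^{-1}\tilde X|/d$. So there is a unique solution, and it is continuous in $r$. By the Neumann series and Step 1, it is holomorphic for $\Im\tau>0$ and continuous up to $\Im\tau=0$. It decays exponentially if $\Im\tau>0$.

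On $[R,3R]$ we have $|\zeta|\approx\eps^2$, so
\begin{equation}\label{eq:near}
\tilde X=\zeta^{-1}\big[(-1,1)+O(\eps)\big].
\end{equation}
As $\ell(R)=O(\eps^4)$, the same holds for $X^\infty(R)$. Hence $\cM[X^\infty]=O(\eps)$.

\emph{Step 3: the flux.} Let $\tau$ be real. On each side of $r_c$, system \eqref{eq:R} is real and traceless, so $\Im(\bar AB)$ is constant. For $r>r_c$ it equals its limit at infinity, which is $\Im(\overline{\zeta h'}h)=-\pi/2$ by the Wronskian of the Bessel functions. The quantity $\Im(\bar A\tilde B)=\Im(\bar AB)+|A|^2\Im\ell$ is continuous at $r_c$. So \eqref{eq:Iml} gives
\[
\Im(\bar AB)(R)=-\frac\pi2-\pi\frac{W'(r_c)}{|\Omega'(r_c)|}|A(r_c)|^2.
\]
Now $\Im\cM=-8\Im(\bar AB)/|B-A|^2$ at $r=R$. Using \eqref{eq:near} and $|\Omega'(r_c)|=2\Gamma r_c^{-3}(1+O(\eps^4))$, we get
\[
\Im\cM[X^\infty]=\pi R^2\Big(\beta^2+\frac{r_cW'(r_c)}\Gamma\Big)+O(\eps^5).
\]
Finally $R^2=\Gamma/(4\omega_0)$, $\beta^2=\eps^2\omega_0^2(1+O(|\tau|+\eps))$ and $r_c=r_*(1+O(|\tau|+\eps))$. Together with the bound on $W''$, these give \eqref{eq:ImM}.
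\end{proof}

\subsection{The dispersion relation}

\begin{proof}[Proof of Theorem \ref{thm:long}]
By Lemma \ref{lem:match}, the unstable frequencies in the disc correspond to the zeros of
\[
G(\tau)=\cM[X^0]-\cM[X^\infty]=\tau+O(\eps)
\]
with $\Im\tau>0$. All zeros satisfy $|\tau|\lesssim\eps$. Work in the half-disc $D^+=\{|\tau|\leq\sqrt\eps,\ \Im\tau\geq0\}$, and note that $|\gamma|/\omega_0\lesssim\eps^4$.

The harmonic function $v=\Im(G-\tau)+\gamma/\omega_0$ is $O(\eps)$ on the arc of $D^+$. It is $O(\eps^{9/2})$ on the diameter, by \eqref{eq:ImM} and because $\cM[X^0]$ is real there. Seen from a point with $|\tau|\leq\sqrt\eps/2$, the arc has harmonic measure $O(\eps^{-1/2}\Im\tau)$. At such points, therefore,
\[
|v|\lesssim\eps^{9/2}+\eps^{1/2}\Im\tau.
\]
At a zero of $G$ we have $\Im\tau=\gamma/\omega_0-v$, and so $\Im\tau=\gamma/\omega_0+O(\eps^{9/2})$. This proves the estimates on $\omega$. It also shows that there is no zero if $\gamma<-C\eps^{13/2}$.

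Suppose that $\gamma>C\eps^{13/2}$, and consider the convex combinations of $G$ and $\tau-i\gamma/\omega_0$. They have negative imaginary part on the diameter, and they equal $\tau+O(\eps)$ on the arc. None vanishes on $\partial D^+$. By the argument principle, $G$ has exactly one zero inside.
\end{proof}

\section{The modes with large $m$}

In this section $W$ is supported in $[0,R_0]$. Constants depend only on $W$, and $\alpha$ denotes a small positive constant. We assume the inequalities of Theorem \ref{thm:rot}, with $\eta=1/C_*$ small, and write
\[
\omega=mc,\qquad y=\Im c\geq0,\qquad s=c-\Omega,\qquad \eps=k/N,\qquad Q=1-\eps^2r^2s^2.
\]
Let $c_*=\frac12\min_{[0,R_0]}\Omega$ and $\eps_*=4/(R_0c_*)$. The equation $\Omega(r_c)=c_*$ has a unique root $r_c$, and $r_c>R_0$. Choose radii
\[
R_0<R_1<R_2<r_c<R_3<R_4
\]
with $R_1,\dots,R_4$ close to $r_c$. Then choose $r_0,\varrho>0$ so small that, for $\eps_*\leq\eps\leq2\eps_*$ and $|c-c_*|\leq\varrho$,
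\begin{equation}\label{eq:geom}
\begin{gathered}
|Q-1|\leq\tfrac1{10}\ \text{ on }[0,r_0]\cup[R_1,R_4],\qquad Q\leq-1\ \text{ on }[R_0/2,R_0]\ \text{ if }c\in\R,\\
\Re s\leq-\varrho\ \text{ on }[0,R_2],\qquad \Re s\geq\varrho\ \text{ on }[R_3,\infty).
\end{gathered}
\end{equation}
From now on $|c-c_*|\leq\varrho$.

The quantities $\tilde Z=Z/m$, $\tilde\Lambda=\Lambda/m$ and $m/N$ are $O(\eta)$, and $\kappa=\eps^2/(1-m^2s^2/N^2)$. System \eqref{eq:R} reads $rX'=m\mathsf MX$, with
\begin{equation}\label{eq:M}
\mathsf M=\begin{pmatrix}-r^2\kappa s\tilde Z&1-r^2\kappa s^2\\ 1+r^2\kappa\tilde Z^2-\frac{rW'}{m^2s}&r^2\kappa s\tilde Z\end{pmatrix}=\begin{pmatrix}0&Q\\1&0\end{pmatrix}+O(\eta)\qquad\text{on }[0,R_4].
\end{equation}
Since $W'=0$ near $r_c$, this matrix has no singularity. Its derivatives in $r$ and $c$ are $O(1)$ on $[0,R_4]$, and it is real for real $c$.

The axis is a regular singular point with exponents $\pm m$. So there is a solution $X^0=r^m((1,1)+o(1))$, which is holomorphic in $c$ and real for real $c$. Note also that
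\begin{equation}\label{eq:conv}
A=s\,\Xi,\qquad B=p/s-\tilde Z\,\Xi.
\end{equation}
Hence $|X|\approx|(\Xi,p)|$ on $(0,R_2]\cup[R_3,R_4]$.

\subsection{The flux and the barrier}

For a solution $X$ define $\cJ=\Im(\bar\Xi p)$.

\begin{lemma}\label{lem:flux}
We have $-r\cJ'\approx my|X|^2$ on $(0,R_2]$ and $r\cJ'\approx my|X|^2$ on $[R_3,R_4]$. On $[R_4,\infty)$, $\cJ'=0$ if $y=0$, and $\cJ'>0$ if $y>0$ and $X\neq0$. Moreover
\begin{equation}\label{eq:cross}
|\cJ(R_3)-\cJ(R_2)|\lesssim my\sup_{[R_2,R_3]}|X|^2.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:flux}]
Write $\Im\kappa=2y\kappa_1\Re s$, where $0<\kappa_1\lesssim1$. From \eqref{eq:R2},
\[
r\cJ'=2my\Big[\Re s\,\big(|\Xi|^2+(|s|^{-4}+r^2\kappa_1)|p|^2\big)-\tilde\Lambda|s|^{-2}\Re(\bar\Xi p)\Big].
\]
Outside $(R_2,R_3)$ we have $|\tilde\Lambda|\leq\varrho\leq|\Re s|$. So the last term is at most half of the first in modulus, which gives the statements on $\cJ'$.

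For \eqref{eq:cross}, note that $\mathsf M$ is traceless and $\Im\mathsf M=O(y)$. Hence $|r\partial_r\Im(\bar AB)|\lesssim my|X|^2$. By \eqref{eq:conv}, $\cJ$ and $\Im(\bar AB)$ differ by $O(y|X|^2)$ at $R_2$ and at $R_3$.
\end{proof}

Let $X_\pm=A\pm B$ and $\|X\|=\max|X_\pm|$. We call $X$ \emph{growing} at a point if $|X_+|\geq|X_-|$ there, and \emph{decaying} otherwise.

\begin{lemma}\label{lem:cone}
Let $X\neq0$ be a solution on $(0,r_0]$ or on $[R_1,R_4]$. If it is growing at some point, it stays growing to the right of that point, where $r\|X\|'\geq\frac34m\|X\|$. If it is decaying at some point, it is decaying to the left of that point, where $r\|X\|'\leq-\frac34m\|X\|$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:cone}]
By \eqref{eq:geom} and \eqref{eq:M}, $|rX_\pm'\mp mX_\pm|\leq\frac m4\|X\|$. This gives the two rates. It also shows that $|X_+|-|X_-|$ is strictly increasing at each of its zeros.
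\end{proof}

\subsection{The outgoing solution}

\begin{lemma}\label{lem:jost}
There is a solution $X^\infty$ on $[R_4,\infty)$ that is holomorphic in $c$ for $y>0$ and continuous for $y\geq0$. It decays exponentially when $y>0$, and its flux satisfies $\cJ(R_4)<0$ for all $y\geq0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:jost}]
No uniformity in $m,k,N,f$ is needed here. Let $\kappa_\infty=k^2/(N^2-\omega^2)$. By \eqref{eq:R2}, the vector $V=(r^{-1/2}\Xi,r^{1/2}p)$ solves
\[
V'=\Big[M_\infty+\frac1r\Big(\frac12+\frac{mf}\omega\Big)\operatorname{diag}(-1,1)+O(r^{-2})\Big]V,\qquad
M_\infty=\begin{pmatrix}0&-m\kappa_\infty\\ \frac{\omega^2-f^2}m&0\end{pmatrix}.
\]
We have $|f|<\Re\omega<N$. The eigenvalues of $M_\infty$ are $\pm i\beta\neq0$, with $\beta$ from \eqref{eq:beta}, and its eigenvectors are $e_\pm=(1,\mp i\beta/(m\kappa_\infty))$.

In this basis the term of order $1/r$ is off-diagonal. So for large $r$ a substitution $V=(I+T/r)\tilde V$, with $T$ holomorphic in $c$, reduces the system to $\tilde V'=(M_\infty+E_1)\tilde V$ with $E_1=O(r^{-2})$. Since $\Im\beta\geq0$, the equation
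\[
\tilde V(r)=\e^{i\beta r}e_+-\int_r^\infty\e^{(r-t)M_\infty}E_1(t)\tilde V(t)\dd t
\]
is solved by contraction in the norm $\sup|\e^{-i\beta r}\tilde V|$ for large $r$. This gives a solution $V=\e^{i\beta r}(e_++o(1))$ with the stated dependence on $c$.

If $y=0$, the flux is constant and equals $-\beta/(m\kappa_\infty)<0$. If $y>0$, it increases strictly to $0$.
\end{proof}

\subsection{The trapped solution}

Here $\Xi$, $p$ and $\cJ$ refer to $X^0$. For $r\leq R_2$ define
\[
\cA(r,c)=\frac m{|X^0(r)|^2}\int_0^r|X^0(t)|^2\frac{{\rm d}t}t.
\]
By Lemma \ref{lem:flux}, $-\cJ(r)\approx y\cA(r,c)|X^0(r)|^2$. For real $c$ let $\vartheta(r,c)$ be a continuous determination of $\arg(\Xi+ip)$ on $(0,R_2]$. Dividing the last relation by $y$ and letting $y\to0$ gives
\begin{equation}\label{eq:angle}
-\partial_c\vartheta(r,c)\approx\cA(r,c).
\end{equation}
By \eqref{eq:conv}, $\vartheta$ differs from a continuous determination of $\arg(A+iB)$ by $O(1)$.

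\begin{lemma}\label{lem:rect}
There are $x_1\in[c_*-\frac\varrho2,c_*-\frac\varrho4]$ and $x_2\in[c_*+\frac\varrho4,c_*+\frac\varrho2]$ such that, for the rectangle $\mathcal R=[x_1,x_2]+i[0,\frac\varrho4]$:
\begin{enumerate}[label=(\roman*)]
\item $\cJ(R_4)\geq0$ for all $c\in\partial\mathcal R$;
\item $\cJ(R_4)<0$ for some $c$ in the interior of $\mathcal R$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:rect}]
\emph{Step 1: choice of the rectangle.} By Lemma \ref{lem:cone}, $X^0$ is growing on $(0,r_0]$. For real $c$ it therefore stays in the first quadrant there. On $[r_0,R_2]$ its argument has derivative $O(m)$. So the monotone function $\vartheta(R_2,\cdot)$ has total variation $O(m)$, and we can choose $x_1,x_2$ with $|\partial_c\vartheta(R_2,x_j)|\lesssim m$.

The function $q=(\Xi-ip)/(\Xi+ip)$, evaluated at $R_2$, satisfies
\[
1-|q|^2=-\frac{4\cJ(R_2)}{|\Xi+ip|^2}\gtrsim y\,\cA(R_2,c).
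\]
In particular $|q|<1$ for $y>0$. On the real axis $q$ is holomorphic and equals $\e^{-2i\vartheta}$. Julia's lemma in the disc of radius $\varrho/4$ tangent to the real axis at $x_j$ gives
\[
1-|q(x_j+iy)|\leq2y|q'(x_j)|\lesssim my,\qquad0<y\leq\varrho/4.
\]
Hence $\cA(R_2,c)\lesssim m$ on the vertical sides of $\mathcal R$. On the top side, $\cA(R_2,c)\lesssim1/y\lesssim1$.

\emph{Step 2: proof of (i).} On the bottom side $\cJ=0$. On the other three sides $X^0$ is growing at $R_2$. Otherwise it would be decaying on $[R_1,R_2]$, and Lemma \ref{lem:cone} would give $\cA(R_2,c)\gtrsim\e^{\alpha m}$, which contradicts Step 1 for large $m$. So $X^0$ is growing on $[R_2,R_4]$. Lemmas \ref{lem:flux} and \ref{lem:cone} now give
\[
|\cJ(R_3)|\lesssim my|X^0(R_3)|^2,\qquad \cJ(R_4)-\cJ(R_3)\gtrsim y\e^{\alpha m}|X^0(R_3)|^2.
\]
Thus $\cJ(R_4)>0$.

\emph{Step 3: the angle makes many turns.} Let $c$ be real. On $[R_0/2,R_0]$ the quadratic form
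\[
\mathsf M_{21}A^2-2\mathsf M_{11}AB-\mathsf M_{12}B^2
\]
is comparable to $|X|^2$, by \eqref{eq:geom} and \eqref{eq:M}. It is conserved when the coefficients are frozen, so its derivative along a solution is $O(|X|^2)$. Hence $|X^0|\approx|X^0(R_0)|$ on this interval, and $\cA(R_0,c)\gtrsim m$. By \eqref{eq:angle},
\[
\vartheta(R_0,x_1)-\vartheta(R_0,x_2)\gtrsim m.
\]
Consider the map that takes the angle of a real solution at $R_0$ to its angle at $R_2$. It is increasing and commutes with translation by $\pi$. By the argument for \eqref{eq:angle}, it is nonincreasing in $c$. Therefore
\begin{equation}\label{eq:turns}
\vartheta(R_2,x_1)-\vartheta(R_2,x_2)\geq\vartheta(R_0,x_1)-\vartheta(R_0,x_2)-\pi\gtrsim m.
\end{equation}

\emph{Step 4: proof of (ii).} Suppose that $X^0$ is growing at $R_4$ for all real $c\in[x_1,x_2]$. This means $AB\geq0$ at $R_4$, so $X^0(R_4)$ stays in one closed quadrant as $c$ varies. By Lemma \ref{lem:cone}, for each $c$ the solution changes quadrant at most once on $[R_2,R_4]$. The variation of $\vartheta(R_2,\cdot)$ on $[x_1,x_2]$ is then $O(1)$, contradicting \eqref{eq:turns}.

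So $X^0$ is decaying at $R_4$ for some real $c\in[x_1,x_2]$. Since this condition is open, it also holds at an interior point of $\mathcal R$. At that point $X^0$ is decaying on all of $[R_1,R_4]$, and Lemmas \ref{lem:flux} and \ref{lem:cone} give
\[
-\cJ(R_2)\gtrsim y\e^{\alpha m}|X^0(R_2)|^2,\qquad|\cJ(R_4)-\cJ(R_2)|\lesssim my|X^0(R_2)|^2.
\]
Thus $\cJ(R_4)<0$.
\end{proof}

\subsection{Matching}

\begin{proof}[Proof of Theorem \ref{thm:rot}]
For any solution, $|\Xi-ip|^2-|\Xi+ip|^2=4\cJ$. Let $F_\pm(c)$ be the values of $\Xi\pm ip$ at $R_4$ for $X^0$. They do not vanish simultaneously, and $|F_-|\geq|F_+|$ on $\partial\mathcal R$ by Lemma \ref{lem:rect}(i).

If $F_-$ had no zero in $\mathcal R$, the maximum principle would give $|F_+/F_-|\leq1$ in $\mathcal R$, contrary to Lemma \ref{lem:rect}(ii). So $F_-$ has a zero in the interior.

Let $q_\infty(c)$ be the value of $(\Xi-ip)/(\Xi+ip)$ at $R_4$ for $X^\infty$. By Lemma \ref{lem:jost}, it is holomorphic inside $\mathcal R$, continuous on $\mathcal R$, and of modulus less than $1$. Hence $|q_\infty F_+|<|F_-|$ on $\partial\mathcal R$. By Rouch\'e's theorem, $F_--q_\infty F_+$ vanishes at an interior point $c$. There $X^0$ and $X^\infty$ are proportional, and $mc$ is an unstable frequency by Lemma \ref{lem:match}.
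\end{proof}

\section{Nonlinear instability}

We use Grenier's method of high order approximate solutions \cite{Gre}; see \cite{AO} for homogeneous columns. Only finitely many Fourier modes occur, so Lemma \ref{lem:spec} provides all the linear estimates we need.

\begin{proof}[Proof of Theorem \ref{thm:nl}]
\emph{Step 1: choice of the mode.} By Lemma \ref{lem:spec}, the number $\lambda_*=\sup_{n\in\Z}\lambda_{nm,nk}$ is finite, and it is positive by assumption. Replacing $(m,k)$ by a nonzero multiple, we may assume that $\lambda:=\lambda_{m,k}>\lambda_*/2$. Let $\mathbf e$ be an eigenfunction with eigenvalue $\lambda+i\lambda'$, and put
\[
\bw_{1,0}=\Re\big(\e^{(\lambda+i\lambda')t}\mathbf e\big),\qquad \bw^{in}=\Re\mathbf e.
\]
The velocity of $\mathbf e$ is nonzero by \eqref{eq:lin}. Since $k\neq0$, the velocity of $\bw_{1,0}$ has zero vertical mean, and its $L^2$ norm is $c_1\e^{\lambda t}$ for some $c_1>0$.

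The perturbation $\bw$ of $(\e^{\nu t\Delta}\bar u,0)$ satisfies
\[
\partial_t\bw=\cL\bw+\nu\Delta\bw+\mathcal B(\e^{\nu t\Delta}\bar u-\bar u)\bw+\mathcal Q(\bw,\bw),
\]
where $\mathcal B(U)\bw=-\mathbb P(U\cdot\nabla\bw+(u\cdot\nabla U,0))$ and $\mathcal Q(\bw,\bw')=-\mathbb P(u\cdot\nabla\bw')$.

\emph{Step 2: the approximate solution.} Fix $J\geq1$, and let $I=\lceil2MJ\rceil$ and $\mu=\lambda/(2M)$. Define
\[
\bw^a=\sum_{j=1}^J\sum_{l=0}^I\delta^j\nu^l\bw_{j,l},
\]
where, for $(j,l)\neq(1,0)$, the term $\bw_{j,l}$ has zero initial data and solves
\[
(\partial_t-\cL)\bw_{j,l}=\Delta\bw_{j,l-1}+\sum_{i=1}^l\frac{t^i}{i!}\mathcal B(\Delta^i\bar u)\bw_{j,l-i}+\sum_{\substack{j_1+j_2=j\\ l_1+l_2=l}}\mathcal Q(\bw_{j_1,l_1},\bw_{j_2,l_2}),\qquad\bw_{j,-1}:=0.
\]
Each $\bw_{j,l}$ lies in finitely many of the spaces $X^s_{nm,nk}$, and only $n=\pm1$ occur when $j=1$. On these spaces the growth bound of $\e^{t\cL}$ is $\lambda$ if $j=1$, and less than $2\lambda$ otherwise. For $(j,l)\neq(1,0)$ it is therefore strictly less than $j\lambda+l\mu$. By induction and Duhamel's formula,
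\[
\|\bw_{j,l}(t)\|_{H^s}\lesssim_{j,l,s}\e^{(j\lambda+l\mu)t}\qquad\text{for all }s.
\]

Let $\chi(t)=\delta\e^{\lambda t}$, and define $T$ by $\chi(T)=\chi_0$, where $\chi_0\leq1$ is chosen below. On $[0,T]$ we have $\nu\e^{\mu t}\leq\delta^{1/(2M)}$, so $(\nu\e^{\mu t})^{I+1}\leq\delta^J\leq\chi^J$. Also $\e^{\nu t\Delta}\bar u$ differs from its Taylor polynomial of degree $I$ in $\nu t$ by $O((\nu t)^{I+1})$ in every $W^{s,\infty}$. Hence $\bw^a$ solves the perturbation equation up to an error $O_J(\chi^{J+1})$ in $H^3$, and
\[
\|\bw^a-\delta\bw_{1,0}\|_{H^4}\leq C_J\,\chi\,(\chi+\delta^{1/(2M)}).
\]

\emph{Step 3: the remainder.} Let $\mathbf r=\bw-\bw^a$, so that $\mathbf r(0)=0$. The Coriolis and buoyancy terms are skew-symmetric, and the viscous term is dissipative. The usual $H^3$ energy estimate gives
\[
\frac{\rm d}{{\rm d}t}\|\mathbf r\|_{H^3}\leq\big(C_0+C\|\bw^a\|_{H^4}+C\|\mathbf r\|_{H^3}\big)\|\mathbf r\|_{H^3}+C_J\chi^{J+1},
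\]
where $C_0$ depends only on $\|\bar u\|_{W^{4,\infty}}$. Choose $J$ with $(J+1)\lambda>C_0+2$, and then $\chi_0$ small. By a continuity argument and Gr\"onwall's inequality, the solution exists on $[0,T]$ and $\|\mathbf r\|_{H^3}\leq C_J\chi^{J+1}$ there.

The base flow does not depend on $z$. So the norm in the theorem is at least
\[
c_1\chi_0-C_J\chi_0(\chi_0+\delta^{1/(2M)}).
\]
This exceeds $c_1\chi_0/2$ once $\chi_0$ and then $\delta_0$ are small enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In case (a) take $k=2\pi/H$. Then $\eps=2\pi/(NH)$ is small and $\gamma=\frac\pi4\Gamma a^2\eps^6(1+o(1))$, so Theorem \ref{thm:long} applies. In case (b) take $m=\lceil C_*(1+|f|)\rceil$. For large $C$ we have $m\leq N/C_*$, and the interval $[\eps_*N,2\eps_*N]$ contains a multiple of $2\pi/H$, so Theorem \ref{thm:rot} applies. In both cases Theorem \ref{thm:nl} gives the nonlinear statement.
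\end{proof}

\end{document}
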